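\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\ver}{ver}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\N}{N}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
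\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\ab}{\mathrm{ab}}

\begin{document}

\title[Dirichlet coefficients and special values]{On Dirichlet coefficients\\ and special values of Artin $L$-series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every linear congruence between the Dirichlet coefficients of Artin $L$-series is inherited by their values at negative integers, once the poles of $p$-adic zeta functions are allowed for. The series may have different degrees, conductors and fields of origin. This extends the congruences of Deligne and Ribet from the abelian characters of one totally real field to all Artin characters at once. The result holds at every prime, including $2$, and needs no hypothesis on $\mu$-invariants or on Galois groups. We also prove a converse: the $p$-adic size of the unramified coefficients of a linear combination of totally odd Artin $L$-series equals the supremum of the norms of its twisted $p$-adic $L$-functions. As applications we obtain linear congruences between the class numbers and $p$-adic regulators of different totally real fields, and a form of the rank zero case of the non-commutative Rubin--Stark Conjecture of Burns and Sano.
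\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background and main results}

Kummer's congruences, in the general form given to them by Deligne and Ribet \cite{DR} (see also \cite{CN}), express a single principle. Fix a totally real field. If a linear combination of its ray class characters is integral on all ideals, then the same combination of $L$-values at a negative integer is integral, up to a denominator caused by the pole of the zeta function.

Non-commutative Iwasawa theory predicts many further congruences. They are usually stated multiplicatively, in terms of $K_1$-groups of group rings. For odd $p$ they were established by Ritter and Weiss \cite{RW} and by Kakde \cite{Kakde} when Iwasawa's $\mu$-invariant vanishes, and by Johnston and Nickel \cite{JN} when the Sylow $p$-subgroups are abelian. Burns and Sano \cite{BS} have built a conjectural theory in every rank, in which integrality is measured by the `Whitehead order' spanned by all reduced norms of matrices over the group ring.

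In this article we show that the original additive principle is true for all Artin $L$-series simultaneously. In the sense of Theorem \ref{padic}(ii) below, it also accounts for all of the linear congruences between their critical values.

\subsubsection{Linear congruences}

The global form of the result is as follows.

\begin{theorem}\label{global}
Let $(\chi_i)_{i\in I}$ be a finite family of Artin characters of $\Gal(\overline\QQ/\QQ)$. Assume that no $\chi_i$ contains the trivial character or a Dirichlet character of prime power conductor. Let $c_i$ be algebraic numbers and set
\[ D(s) := \sum_{i\in I} c_i L(\chi_i,s) = \sum_{n\ge 1} a_n n^{-s}. \]
If every $a_n$ is an algebraic integer, then $D(-j)$ is an algebraic integer for every $j\ge 1$.
\end{theorem}

The example $\zeta(-1)=-1/12$ shows that some restriction on one-dimensional constituents is needed. The $\chi_i$ may be reducible, so $D(s)$ can be a polynomial in Artin $L$-series. Even for abelian $L$-series of a single field the hypothesis is weaker than that of \cite{DR}, since ideals of equal norm are collected together before integrality is imposed.

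The method also applies to zeta functions. In the next result $r_K(n)$ is the number of integral ideals of $K$ of norm $n$, and $h_K$, $D_K$ and $R_{K,p}$ are the class number, discriminant and $p$-adic regulator. We set $w_k := |H^0(\QQ,\QQ/\ZZ(k))|$.

\begin{corollary}\label{zeta}
Let $(K_i)_{i\in I}$ be totally real fields, none of which contains a non-trivial abelian extension of $\QQ$. Let $c_i$ and $m\neq 0$ be integers such that $\sum_i c_i r_{K_i}(n)\equiv 0 \pmod m$ for all $n\ge 1$. Then the following claims are valid.
\begin{itemize}
\item[(i)] For every even $k\ge 2$ one has $\sum_i c_i\, 2^{-[K_i:\QQ]}\, w_k\,\zeta_{K_i}(1-k)\in m\ZZ$.
\item[(ii)] For every prime $p$ one has
\[ p\sum_i c_i\,\frac{h_{K_i}R_{K_i,p}}{\sqrt{D_{K_i}}}\prod_{\mathfrak p\mid p}(1-\N\mathfrak p^{-1})\in m\ZZ_p, \]
where the $i$-th product is over the $p$-adic places of $K_i$.
\end{itemize}
\end{corollary}

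\subsubsection{$p$-adic $L$-functions}\label{padic intro}

Fix a prime $p$ and write $\Gamma$ for the Galois group of the cyclotomic $\ZZ_p$-extension of $\QQ$. For $n$ prime to $p$ let $[n]\in\Gamma$ be its Artin symbol. Let $\omega$ be the Teichm\"uller character (of conductor $4$ if $p=2$) and $\langle\cdot\rangle$ the character $[n]\mapsto n/\omega(n)$ of $\Gamma$. We write $\|\cdot\|$ for the Gauss norm on the fraction field of $\overline\QQ_p\otimes_{\ZZ_p}\ZZ_p[[\Gamma]]$.

Let $\chi$ be a totally odd Artin character of $\Gal(\overline\QQ/\QQ)$ and $M$ a multiple of $p$. By \cite{DR} and Brauer induction (see \cite{Greenberg}), this fraction field contains a unique element $\cL_M(\chi)$ such that
\begin{equation}\label{interp}
(\langle\cdot\rangle^j\nu)(\cL_M(\chi)) = 2^{-\chi(1)}L_M(\chi\nu\omega^{-j},-j)
\end{equation}
for all $j\ge1$ and all characters $\nu$ of $\Gamma$ of finite order. Here $L_M$ is the $L$-series without its Euler factors at the primes dividing $M$. The formula also holds for $j=0$ and almost all $\nu$.

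Our main result is the following. In it $a_n(\chi)$ is the $n$-th coefficient of $L(\chi,s)$.

\begin{theorem}\label{padic}
Let $p$ be any prime, $(\chi_i)_{i\in I}$ a finite family of totally odd Artin characters of $\Gal(\overline\QQ/\QQ)$ and $c_i$ elements of $\overline\QQ_p$. Set $a_n := \sum_i c_i a_n(\chi_i)$. Then the following claims are valid.
\begin{itemize}
\item[(i)] For every multiple $M$ of $p$ one has
\[ \Bigl\|\sum_i c_i\cL_M(\chi_i)\Bigr\| \le \max_{(n,M)=1}|a_n|_p. \]
\item[(ii)] Let $M_0$ be a common multiple of $p$ and the conductors of the $\chi_i$. Then
\[ \sup_{M,\psi}\,\Bigl\|\sum_i c_i\cL_M(\chi_i\psi)\Bigr\| = \max_{(n,M_0)=1}|a_n|_p, \]
where $M$ runs over multiples of $M_0$ and $\psi$ over even Dirichlet characters modulo $M$.
\end{itemize}
\end{theorem}

For a single character, equality in claim (i) is the conjecture that the analytic $\mu$-invariant vanishes. Claim (ii) is an unconditional substitute for this conjecture that applies to all linear combinations.

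To pass from Gauss norms to values we use the $p$-adic Artin Conjecture. Greenberg \cite{Greenberg} deduced it from the classical main conjecture, which is now known for all $p$ (see \cite{Wiles} and \cite[\S4.1]{Kurihara}). It gives the following.
\begin{itemize}
\item[(P)] If $\chi$ is irreducible, then $\cL_M(\chi)$ belongs to $\overline\QQ_p\otimes_{\ZZ_p}\ZZ_p[[\Gamma]]$ unless $\chi=(\omega\nu)^{-1}$ for a character $\nu$ of $\Gamma$. In that case its only singularity is a simple pole at $\langle\cdot\rangle^{-1}\nu$.
\end{itemize}

\subsubsection{Whitehead orders}

Let $L/K$ be a Galois extension of number fields with group $G$. Let $\Pi$ be a finite set of places of $K$ containing those that are archimedean or ramify in $L$, and $\Pi'$ a finite set of places disjoint from $\Pi$. As in \cite[\S6.2]{BS} we use the Stickelberger element
\[ \theta_{L/K,\Pi,\Pi'}(0) = \sum_\chi L_{\Pi,\Pi'}(\check\chi,0)\,e_\chi, \]
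where $\chi$ runs over the irreducible characters of $G$. For a discrete valuation ring $B$ of characteristic zero, the Whitehead order $\xi(B[G])$ is the $B$-span of the reduced norms of all square matrices over $B[G]$.

\begin{theorem}\label{white}
Let $B$ be the ring of Witt vectors of $\overline\FF_p$. Then the following claims are valid.
\begin{itemize}
\item[(i)] $\xi(B[G])$ is the $B$-span of the Dirichlet coefficients $\sum_\chi a_\fn(\chi)e_\chi$, where $\fn$ runs over the integral ideals of $K$ that are prime to $\Pi$.
\item[(ii)] Assume that $p$ is odd, that $\Pi$ contains the $p$-adic places, and that $\Pi'\neq\emptyset$ if $\mu_p\subset L$. Then $\theta_{L/K,\Pi,\Pi'}(0)$ belongs to $\xi(B[G])$.
\end{itemize}
\end{theorem}

Claim (ii) is the rank zero case of the non-commutative Rubin--Stark Conjecture \cite[Conj.~6.8]{BS} for such data, after an unramified extension of coefficients. It falls short of that conjecture in two ways. First, $B\otimes\xi(\ZZ_p[G])$ can be smaller than $\xi(B[G])$. Second, we prove nothing about the conjectures of \cite{BS} in positive rank, which contain Stark's conjecture.

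\subsubsection{The method and earlier work}

In Part I we show that reduced norms are linear combinations of Dirichlet coefficients. We then give a criterion for a multiplicative function on characters to be such a combination. In Part II we verify this criterion for zeta values by means of an equivariant Shintani decomposition.

The criterion applies only to units, and this is where one would usually assume that $\mu=0$. We avoid that assumption by introducing a second variable. It comes from a sequence of auxiliary primes, chosen so that the $L$-functions do not vanish modulo $p$ in the limit.

In the cases covered by \cite{RW}, \cite{Kakde} or \cite{JN}, one could deduce Theorem \ref{padic}(i) from those articles together with \S\ref{coeff section} and the last step in \S\ref{proof i}. We have not found the statement, or its converse, in the literature. Unconditional bounds for the denominators of non-abelian Stickelberger elements were obtained by Ellerbrock and Nickel \cite{EN}.

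Several of our tools come from elsewhere. The `transfer families' of \S\ref{transfer section} recast the M\"obius--Wall congruences of \cite{RW} in the manner of Dress's monomial Burnside ring \cite{Dress}. The induction on a central element follows Oliver \cite{Oliver}. The use of additive characters in \S\ref{shintani section} is due to Cassou-Nogu\`es \cite{CN}. Limits over auxiliary primes go back to Taylor and Wiles \cite{TW}, and we take them along an ultrafilter as Scholze does in \cite{Scholze}. Tame ramification is used in related ways by Bullach, Burns, Daoud and Seo \cite{BBDS} and by Kriz and Nordentoft \cite{KN}.

The deepest result that we use is the \emph{abelian} equivariant main conjecture (Theorem \ref{imc} below), which rests on \cite{DK} and \cite{DKSW}.

\subsection{General notation}

We regard $\overline\QQ$ as a subfield of $\mathbb C$ and fix an embedding of it in $\overline\QQ_p$. A `character' is the character of a representation with finite image, and a `virtual character' is a difference of two such. We write $\tau$ for complex conjugation, and call $\chi$ totally odd if $\chi(\tau)=-\chi(1)$. For a place $v$ we set $P_v(\chi,t):=\det(1-t\Fr_v\mid V_\chi^{I_v})$. If $S$ is the set of primes dividing $M$, then we also write $\cL_S$ for $\cL_M$.

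If $\rho$ is a representation of a finite group $G$ with character $\chi$, and $x$ is a square matrix over a group ring of $G$, then we set $\Det(x)(\chi):=\det\rho(x)$.

\section*{\large Part I: Determinants over group rings}

\section{Dirichlet coefficients and reduced norms}\label{coeff section}

Fix a Galois extension of number fields $L/K$ with group $G$. Let $\cO$ be the valuation ring of a finite extension of $\QQ_p$, and $(\rho_i)_{i\in I}$ a finite family of representations of $G$ over $\cO$, with characters $\chi_i$.

\begin{definition}
We write $\cA$ for the $\cO$-subalgebra of $\cO^I$ generated by the coefficients of the polynomials $(\det(1-t\rho_i(g)))_{i\in I}$ for $g$ in $G$. For a flat $\cO$-algebra $B$ we regard $\cA_B:=B\otimes_\cO\cA$ as a subalgebra of $B^I$.
\end{definition}

We shall use Amitsur's identity \cite{Amitsur}. If $y_1,\dots,y_r$ are square matrices of equal size over a commutative ring, then
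\begin{equation}\label{amitsur}
\det\Bigl(1-t\sum_j y_j\Bigr)=\prod_w\det(1-t^{|w|}y_w).
\end{equation}
Here $w$ runs over the non-periodic words in $r$ letters, up to cyclic permutation, and $y_w$ is the corresponding product.

\begin{proposition}\label{coeff}
Let $B$ be a flat $\cO$-algebra. Then the following claims are valid.
\begin{itemize}
\item[(i)] Let $\Pi$ be any finite set of places containing those that ramify in $L$. Then $\cA$ is the $\cO$-span of the vectors $(a_\fn(\chi_i))_i$ with $\fn$ prime to $\Pi$.
\item[(ii)] For every square matrix $x$ over $B[G]$ the vector $(\Det(x)(\chi_i))_i$ belongs to $\cA_B$.
\item[(iii)] An element of $\cA_B$ whose coordinates are units is a unit of $\cA_B$.
\end{itemize}
\end{proposition}

\begin{proof}
The algebra $\cA$ is also generated by the coefficients of the series $(\det(1-t\rho_i(g))^{-1})_i$. Each vector $(a_\fn(\chi_i))_i$ is a monomial in these coefficients. Every monomial occurs in this way, because each conjugacy class is the Frobenius class of infinitely many places. This proves claim (i).

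For claim (ii) write $x=1-\sum_g y_g\, g$ with matrices $y_g$ over $B$. The coefficients of $\det(1-t\,y\otimes y')$ are given by integer polynomials in those of $\det(1-ty)$ and $\det(1-ty')$, and these polynomials do not depend on the sizes of $y$ and $y'$. Hence (\ref{amitsur}) shows that the polynomial $(\det(1-t\sum_g y_g\otimes\rho_i(g)))_i$ has coefficients in $\cA_B$. Now set $t=1$.

Claim (iii) holds because $B^I$ is integral over $\cA_B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{white}(i)]
Apply Proposition \ref{coeff} to the family of all irreducible characters. By faithful flatness, it shows that $\xi(B[G])$ is contained in the span of the Dirichlet coefficients. It also shows that this span is generated as an algebra by the coefficients of the polynomials ${\rm Nrd}(1-tg)$. Since $B$ has infinite residue field, Lagrange interpolation writes each such coefficient as a $B$-linear combination of elements ${\rm Nrd}(1-bg)$ with $b\in B$. As $\xi(B[G])$ is a ring, the reverse inclusion follows.
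\end{proof}

\section{Transfer families}\label{transfer section}

\subsection{Definition and first properties}

Let $P$ be a finite $p$-group and $B$ a commutative ring with an endomorphism $\varphi$. For subgroups $U\le V$ of $P$ with $[V:U]=p^j$ we write
\[ \ver^V_U:B[V^\ab]\to B[U^\ab] \]
for the ring homomorphism that is $\varphi^j$ on $B$ and the transfer map on $V^\ab$. These maps are transitive and commute with conjugation.

\begin{definition}
A `labelled $P$-set' is a finite $P$-set $Y$ together with elements $w_y\in B[P_y^\ab]$ for $y\in Y$, where $P_y$ is the stabiliser of $y$, such that $w_{gy}=gw_yg^{-1}$. The associated `transfer family' is the tuple $(t_U)_{U\le P}$ given by
\[ t_U:=\sum_{y\in Y^U}\ver^{P_y}_U(w_y)\in B[U^\ab]. \]
We write $\cT(P,B)$ for the set of all transfer families.
\end{definition}

By taking disjoint unions and products one sees that $\cT(P,B)$ is a subring of $\prod_U B[U^\ab]$. Labels on orbits of the same type can be added. Hence every transfer family arises from a labelling of the single set $\coprod_{V\le P}P/V$.

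In the rest of \S\ref{transfer section} we take $B$ to be the ring of Witt vectors of an algebraically closed field $k$ of characteristic $p$, and $\varphi$ to be its Frobenius automorphism. Characters take values in an algebraic closure of $B[1/p]$.

For $x\in B[P]$ let $N_U(x)$ be the determinant of $x$ on the free $B[U^\ab]$-module $B[P]\otimes_{B[U]}B[U^\ab]$. Then $\eta(N_U(x))=\Det(x)(\Ind_U^P\eta)$ for every linear character $\eta$ of $U$.

\begin{lemma}\label{det family}
The following claims are valid.
\begin{itemize}
\item[(i)] $\cT(P,B)$ is $p$-adically closed. A transfer family that consists of units is a unit of $\cT(P,B)$.
\item[(ii)] For every $x\in B[P]$ the tuple $(N_U(x))_U$ is a transfer family.
\end{itemize}
\end{lemma}

\begin{proof}
Set $\cT:=\cT(P,B)$. Labelling a point by an element of $B$ gives a ring homomorphism $B\to\cT$. Since $\varphi$ is bijective, $\prod_UB[U^\ab]$ is finite over $B$ by means of this map. Claim (i) follows.

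For claim (ii) we may therefore assume that $x=1-\sum_j b_jg_j$, where the sum is finite, $g_j\in P$ and each $b_j$ is a Teichm\"uller representative.

First consider a single such term $bg$. For $h\in P$ and $U\le P$ let $f$ be the least positive integer with $hg^fh^{-1}\in U$, and set $e_U(h):=b^fhg^fh^{-1}\in B[U^\ab]$. Then
\[ N_U(1-tbg)=\prod_{h\in U\backslash P/\langle g\rangle}(1-t^fe_U(h)). \]
For a $U$-invariant function $y:P/\langle g\rangle\to\ZZ_{\ge0}$ set $w_U(y):=\prod_h e_U(h)^{y(h)}$, with $h$ running over the same double cosets. Since $\varphi(b)=b^p$, the double coset formula for the transfer gives $\ver^V_U(w_V(y))=w_U(y)$ whenever $y$ is $V$-invariant. In addition, the integer $\deg y:=|U|\sum_h f\,y(h)$ is the sum of $y$ over all elements of $P$, and so does not depend on $U$.

The functions of a given degree thus form a labelled $P$-set. Expanding the product, we find that for every $a\ge1$ one has
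\[ \bigl(N_U(1-s^{a|U|}bg)^{-1}\bigr)_U\in 1+s\cT[[s]]. \]
By (\ref{amitsur}), the polynomial $(N_U(1-s^{|U|}\sum_jb_jg_j))_U$ therefore has coefficients in $\cT$. Now set $s=1$.
\end{proof}

\subsection{The case of $p$-groups}

We first record a property of the logarithm.

\begin{lemma}\label{log}
Let $\langle z\rangle$ be a group of order $p$ and $B'$ a commutative $B[\langle z\rangle]$-algebra that is finite and free. Set $J:=(1-z)B'$. Then $\log(1+p^jJ)\subseteq p^jJ$ for all $j\ge0$, and $\log:1+J\to J$ is surjective. If $B'$ is local, then the kernel of this map is $\langle z\rangle$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive $p$-th root of unity. Set $\varpi:=1-\zeta$ and $B'':=B'\otimes_{B[\langle z\rangle]}B[\zeta]$. The map $B'\to B''$ identifies $J$ with $\varpi B''$. The first claim holds because $\varpi^n/n$ is always divisible by $\varpi$.

The logarithm is a bijection from $1+\varpi^2B''$ to $\varpi^2B''$. Since $\varpi^{p-1}\equiv-p\pmod{\varpi^p}$, one also has
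\[ \log(1-\varpi x)\equiv\varpi(x^p-x)\pmod{\varpi^2}. \]
Finally, $x\mapsto x^p-x$ is surjective on any finite commutative $k$-algebra, and has kernel $\FF_p$ if the algebra is local.
\end{proof}

Let $G$ be a finite group and $t_H\in B[H^\ab]^\times$ a unit for each subgroup $H$. We say that a homomorphism $\theta$ on the group of virtual characters of $G$ is `attached to' $(t_H)_H$ if
\[ \theta(\Ind_H^G\eta)=\eta(t_H) \]
for all $H$ and all linear characters $\eta$ of $H$.

\begin{proposition}\label{pgroup}
If $\theta$ is attached to a transfer family of units $(t_U)_{U\le P}$, then $\theta=\Det(x)$ for some $x\in B[P]^\times$.
\end{proposition}

\begin{proof}
We use induction on $|P|$, the case of the trivial group being clear. By Lemma \ref{det family} we may at any stage divide $\theta$ by the determinant of a unit.

Fix a central element $z$ of order $p$. The images of the $t_U$ with $z\in U$ form a transfer family for $P/\langle z\rangle$, and units of $B[P/\langle z\rangle]$ lift to $B[P]$. By induction we may therefore assume that $\theta$ is trivial on the characters of $P/\langle z\rangle$. This means that
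\begin{equation}\label{mod z}
t_U\in1+(1-z)B[U^\ab]\quad\text{whenever } z\in U.
\end{equation}

Fix $g\in P$, write $C$ for its centraliser and set $A:=\langle g,z\rangle$. We claim that
\begin{equation}\label{central}
t_A\in1+[C:A](1-z)B[A].
\end{equation}
To see this, choose a labelled set $Y$ for the family $(t_U-1)_U$. For $y\in Y^A$ set $w(y):=\ver_A^{P_y}(w_y)$. This function is $C$-invariant since $A$ is central in $C$. If $A\subsetneq V\subseteq C$, then $\ver^V_A(z)=z^{[V:A]}=1$, and so (\ref{mod z}) gives
\[ \sum_{y\in Y^V}w(y)=\ver^V_A(t_V-1)=0. \]
By descending induction on $V$, the sum of $w$ over the points whose stabiliser in $C$ is exactly $V$ also vanishes. Only the free $C/A$-orbits of $Y^A$ remain, and so $t_A-1$ is divisible by $[C:A]$. Since $B[A]/(1-z)$ is torsion-free, this proves (\ref{central}).

Every irreducible character of $P$ is induced from a linear character of a subgroup containing $z$. Hence $\log\theta$ is defined, and we can write $\log\theta(\chi)=\sum_{g}a_g\chi(g)$, where $g$ runs over conjugacy classes. The formula for induced characters gives
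\[ \log t_A=\sum_{h\in A}[Z_P(h):A]\,a_h\,h. \]
Each $gz^j$ has centraliser $C$. So (\ref{central}) and Lemma \ref{log} show that $a_{gz^j}\in B$ and $\sum_{j=0}^{p-1}a_{gz^j}=0$. In particular $a_g=0$ if $g$ is conjugate to $gz$. Otherwise the $gz^j$ lie in distinct classes.

It follows that $\log\theta(\chi)=\chi((1-z)y)$ for some $y\in B[P]$ and all $\chi$. Choose a monic $F\in B[T]$ with $F(y)=0$, and apply Lemma \ref{log} to $B[\langle z\rangle][T]/(F)$. We obtain $u\in1+(1-z)B[P]$ with $\log u=(1-z)y$. After dividing by $\Det(u)$ we may assume both (\ref{mod z}) and $\log\theta=0$.

Lemma \ref{log} now shows that $t_U$ is a power of $z$ whenever $z\in U$. After dividing by a power of $\Det(z)$ we may assume that $t_P=1$. Suppose that $z\in U\subset V$, that $[V:U]=p$ and that $t_V=1$. Then $t_U-1=t_U-\ver^V_U(t_V)$ is a sum over free $V/U$-orbits, and so has the form $\sum_{v\in V/U}vbv^{-1}$. Its coefficient at the identity is thus divisible by $p$, and this forces $t_U=1$. By descending induction $t_U=1$ for all $U$ containing $z$, and so $\theta=1$.
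\end{proof}

\subsection{Arbitrary finite groups}

We return to the notation of \S\ref{coeff section}. Let $B'$ be the valuation ring of a finite extension of $B[1/p]$ that contains $\cO$ and the $|G|$-th roots of unity, and let $\pi$ be a uniformiser of $B'$.

By a $p$-elementary subgroup of $G$ we mean a subgroup $C\times P$ with $P$ a $p$-group and $C$ cyclic of order prime to $p$. A linear character $\lambda$ of $C$ induces maps $B[(C\times U)^\ab]\to B[U^\ab]$, which we also denote by $\lambda$.

\begin{theorem}\label{criterion}
Let $\theta$ be attached to a family of units $(t_H)_{H\le G}$. Assume that $(\lambda(t_{C\times U}))_{U\le P}$ is a transfer family for every $p$-elementary subgroup $C\times P$ and every linear character $\lambda$ of $C$. Then $(\theta(\chi_i))_i$ belongs to $\cA_{B'}$.
\end{theorem}

\begin{proof}
We first show that $\theta(\chi)\equiv1\pmod\pi$ if the virtual character $\chi$ vanishes on all elements of order prime to $p$. By Brauer's theorem such a $\chi$ is a sum of terms $\Ind_{P\times E}^G(\chi'\otimes\chi'')$. Here $P$ is a $p$-group, $E$ is nilpotent of order prime to $p$, $\chi'$ has degree zero and $\chi''$ is irreducible, and hence monomial. By \cite[Prop.~1.5]{Deligne}, $\chi'$ is an integer combination of terms $\Ind_U^P(\eta-1)$ with $\eta$ linear. So $\theta(\chi)$ is a product of powers of ratios $(\eta\eta')(t_H)/\eta'(t_H)$ in which $\eta$ has $p$-power order. Each such ratio is $1$ modulo $\pi$.

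The decomposition map is surjective, so $\theta$ modulo $\pi$ is a homomorphism from the Grothendieck group of $k[G]$-modules to $k^\times$. The determinants of a unit of $B[G]$ on the simple $k[G]$-modules can be prescribed freely. Hence there is an $x\in B[G]^\times$ for which $\theta':=\theta/\Det(x)$ is congruent to $1$ modulo $\pi$.

Next, the field $B[1/p]$ contains all roots of unity of order prime to $p$. By \cite[\S12.6, Th.~28]{Serre} there is therefore an identity $n\cdot1=\sum_E\Ind_E^G\alpha_E$ in which $n$ is prime to $p$, each $E$ is $p$-elementary and each $\alpha_E$ is a difference of characters of $B[E]$-lattices. For $E=C\times P$ one has $B[E]=\prod_\lambda B[P]$. So Proposition \ref{pgroup} gives $x_E\in B[E]^\times$ with $\theta\circ\Ind_E^G=\Det(x_E)$. Thus
\[ \theta(\chi)^n=\prod_E\Det(x_E)(\alpha_E\cdot\chi|_E). \]
If $\alpha$ is a representation of $E$ over $B$, then $\chi\mapsto\Det(x_E)(\alpha\otimes\chi|_E)$ is the determinant of the invertible matrix over $B[G]$ obtained from $x_E$ by the substitution $g\mapsto\alpha(g)g$.

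Proposition \ref{coeff} now shows that $v:=(\theta'(\chi_i)^n)_i$ belongs to $\cA_{B'}$. Since $\theta'\equiv1\pmod\pi$, the vector $(\theta'(\chi_i))_i$ is the sum of the series $\sum_j\binom{1/n}{j}(v-1)^j$, and so also belongs to $\cA_{B'}$. Multiplying by $(\Det(x)(\chi_i))_i$ finishes the proof.
\end{proof}

\section*{\large Part II: Values of Artin $L$-series}

\section{Zeta values as transfer families}\label{shintani section}

In \S\ref{cones} and \S\ref{signs} we fix a totally real field $F$ and a $p$-group $P$ of automorphisms of $F$.

\subsection{An equivariant Shintani decomposition}\label{cones}

Fix an integer $f\ge3$ that is divisible by all primes that ramify in $F$, and a prime $\ell\nmid 2pf$. For an integral ideal $\fa$ of a subfield of $F$ we set
\[ w(\fa):=\prod_{\fl\mid\ell}(\N\fl\cdot 1_{\fl\mid\fa}-1). \]
For a narrow ray class $\fc$ modulo $f$ of that subfield, let $Z(\fc)$ be the value at $s=0$ of $\sum_{\fa\in\fc}w(\fa)\N\fa^{-s}$. Then for every character $\eta$ of the ray class group one has
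\begin{equation}\label{smooth}
\sum_\fc Z(\fc)\eta(\fc)=\prod_{\fl\mid\ell}(\N\fl\cdot\eta(\fl)-1)\cdot L_f(\eta,0).
\end{equation}

Let $B$ be a $\ZZ[1/\ell,\mu_\ell]$-algebra with an endomorphism $\varphi$ that raises the elements of $\mu_\ell$ to the $p$-th power.

\begin{proposition}\label{shintani}
Each $Z(\fc)$ belongs to $\ZZ[1/\ell,\mu_\ell]$. Suppose given, for each $U\le P$, a function $h_U$ from the narrow ray class group of $F^U$ modulo $f$ to $B[U^\ab]$. Assume that
\[ h_{gUg^{-1}}(g\fa)=g\,h_U(\fa)\,g^{-1}\quad\text{and}\quad h_U(\fa\cO_{F^U})=\ver^V_U(h_V(\fa)) \]
for all $g\in P$ and $U\le V$. Then the elements $t_U:=\sum_\fc Z(\fc)h_U(\fc)$ form a transfer family.
\end{proposition}

\begin{proof}
A `pair' for $F^U$ will mean $(\fa,\alpha)$, where $\fa$ is an integral ideal of $F^U$ prime to $f$ and $\alpha$ is an additive character of $\fa^{-1}/\ell\fa^{-1}$ that is non-trivial on each primary component. Summing over $\alpha$ gives $w(\fa)=\sum_\alpha\alpha(1)$.

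The extension $F/F^U$ is unramified outside $f$, and $|U|$ is prime to $\ell$. Hence $(\fa,\alpha)\mapsto(\fa\cO_F,\alpha\circ\Tr)$ identifies the pairs for $F^U$ with the $U$-fixed pairs for $F$. We shall divide the pairs for $F$ into finitely many cells, in a way that is compatible with the action of $P$.

Consider triples $\ft=(\fb,a,\alpha)$. Here $\fb$ is a fractional ideal of $F$, $a$ is a coset that generates $\fb/f\fb$, and $\alpha$ is a character of $\fb/\ell\fb$ that is non-trivial on each primary component. Let $F_+^\times$ be the group of totally positive elements of $F$. Then $\cP:=F_+^\times\rtimes P$ acts on the triples, and $F_+^\times$ has finitely many orbits. The assignment
\begin{equation}\label{param}
(\ft,x)\mapsto(x\fb^{-1},\alpha(x\,\cdot\,)),\qquad x\in a\cap F_+^\times,
\end{equation}
gives a $P$-equivariant bijection from $F_+^\times$-orbits to pairs for $F$.

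Let $E_\ft$ be the set of $x\in\fb\cap F_+^\times$ with $\alpha(x)\ne1$, and let $K_\ft$ be its closed convex hull in $F\otimes\RR$. The norm has a positive lower bound on $E_\ft$, so $K_\ft$ lies in the open positive orthant. The set $E_\ft$ is stable under a subgroup of finite index in the units. By Dirichlet's theorem (or trivially, if $F=\QQ$) it follows that $K_\ft$ is stable under translation by the closed orthant. Hence each ray in the open orthant meets the boundary $\partial K_\ft$ exactly once.

A non-zero linear form that attains a minimum on $K_\ft$ has non-negative coefficients. None of them is zero, since otherwise the action of the units would make the infimum $0$. The proper faces of $K_\ft$ are therefore polytopes with vertices in $E_\ft$. The forms with minimum $1$ at some point of a given compact subset of $\partial K_\ft$ make up a compact set, so the faces are locally finite. The units act cocompactly on $\partial K_\ft$. So there are only finitely many $F^\times_+$-orbits of couples $(\ft,\sigma)$ with $\sigma$ a proper face of $K_\ft$.

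The stabiliser $\cP_\sigma$ of $(\ft,\sigma)$ meets $F_+^\times$ trivially, and so is a $p$-group. For one couple in each $\cP$-orbit choose a vertex $v_1$ of $\sigma$ and set
\[ b_\sigma:=\ell\sum_{v\text{ a vertex of }\sigma}v+\sum_{\gamma\in\cP_\sigma}\gamma v_1\in\fb. \]
This vector is fixed by $\cP_\sigma$ and lies in the relative interior of the cone over $\sigma$. Moreover $\alpha(b_\sigma)=\alpha(v_1)^{|\cP_\sigma|}\ne1$. We extend the definition to all couples by equivariance.

For each $\ft$, the open simplicial cones spanned by $b_{\sigma_1},\dots,b_{\sigma_r}$, for chains $\sigma_1\subsetneq\dots\subsetneq\sigma_r$, partition the open orthant. An element of $\cP$ that stabilises both $\ft$ and such a cone fixes the cone pointwise.

Via (\ref{param}), the $F_+^\times$-orbits of these cones partition the pairs for $F$ into a finite $P$-set $Y$ of non-empty cells. The stabiliser of a cell fixes each of its pairs. So the pairs for $F^U$ are exactly those that lie in the cells of $Y^U$.

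Fix a cell $y$ with stabiliser $V$, and a pair $(\fa,\alpha)$ in it. Represent $y$ by the triple $(\fa^{-1},1,\alpha)$ and a cone that contains $1$, with generators $b_1,\dots,b_r$ as above. An element of $\cP$ that fixes $1$ lies in $P$, so $V$ fixes this cone pointwise. The points of $1+f\fa^{-1}$ in the cone therefore lie in $F^V$. They can be written uniquely as $x_m+\sum_jn_jfb_j$, with $n_j\ge0$ and $x_m$ in a finite set.

For $U\le V$ let $(\fa_U,\alpha_U)$ be the pair for $F^U$ that corresponds to $(\fa,\alpha)$. The pairs for $F^U$ in $y$ are then $(x\fa_U,\alpha_U(x\,\cdot\,))$, with $x$ one of the above points. All the ideals $x\fa_U$ lie in the ray class of $\fa_U$. Since $\alpha_U(fb_j)\neq1$, Shintani's formula \cite[Prop.~1]{Shintani} shows that the value at $s=0$ of $\sum_x\alpha_U(x)\N(x\fa_U)^{-s}$ is
\[ z_U(y):=\sum_m\alpha_U(x_m)\prod_j(1-\alpha_U(fb_j))^{-1}\in\ZZ[1/\ell,\mu_\ell]. \]
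This proves the first claim, and shows that $t_U=\sum_{y\in Y^U}z_U(y)h_U(\fa_U)$.

On $\fa_V^{-1}$ one has $\alpha_U=\alpha_V^{[V:U]}$. Hence $z_U(y)h_U(\fa_U)=\ver^V_U(z_V(y)h_V(\fa_V))$. The family $(t_U)_U$ is thus obtained by giving $y$ the label $z_V(y)h_V(\fa_V)$.
\end{proof}

\subsection{Real places}\label{signs}

The next result accounts for the power of $2$ in (\ref{interp}).

Let $\epsilon$ be the quadratic character of conductor $4$. For $U\le P$ let $\cY_U$ be the Galois group of the maximal abelian extension of $F^U$, and let $\epsilon_U$ be the character of $\cY_U$ induced by $\epsilon$. Let $\cN_U\cong(\ZZ/2)^{[F^U:\QQ]}$ be the subgroup generated by the complex conjugations. We omit the subscript when $U$ is trivial.

As $F$ is totally real, the identity component of its idele class group is uniquely divisible. Hence the transfer identifies $\cY_U$ with $\cY^U$, and $\cN_U$ with $\cN^U$.

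\begin{lemma}\label{section}
There is a $P$-stable open and closed subset $\Omega$ of $\cY$ such that, for every $U\le P$, the set $\Omega\cap\cY_U$ lies in $\ker\epsilon_U$ and is a set of representatives of $\cY_U/\cN_U$.
\end{lemma}

\begin{proof}
The group $\cN$ is a free $\FF_2[P]$-module. So a point of $\cY/\cN$ with stabiliser $V$ has a lift $y$ in $\cY_V$. After multiplying by a complex conjugation we may assume that $\epsilon_V(y)=1$. Then $\epsilon_U(y)=\epsilon_V(y)^{[V:U]}=1$ for all $U\le V$.

Let $O$ be a small enough $V$-stable open and closed neighbourhood of $y$. Then $O$ is disjoint from its translates under the elements of $\cN\rtimes P$ outside $V$, and each $\epsilon_U$ is trivial on $O\cap\cY_U$. The set $P\cdot O$ is thus an equivariant section over a $P$-stable open and closed subset of $\cY/\cN$. Cover $\cY/\cN$ by finitely many such subsets, shrink them to make them disjoint, and let $\Omega$ be the union of the sections over them. The representative in $\Omega$ of a $U$-fixed element is again $U$-fixed, which gives the final assertion.
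\end{proof}

Suppose that $4\mid f$ and that $\Omega$ is defined modulo $f$. Let $\eta$ be a ray class character of $F^U$ modulo $f$ that is trivial on $\cN_U$. The totally odd part of the Fourier expansion of $\eta\cdot1_\Omega$ on $\cY_U$ is $2^{-[F^U:\QQ]}\eta\epsilon_U$. Also $L_f(\eta',0)=0$ for every $\eta'$ that is not totally odd. So (\ref{smooth}) gives
\begin{equation}\label{halved}
\sum_\fc Z(\fc)1_\Omega(\fc)\eta(\fc)=2^{-[F^U:\QQ]}\prod_{\fl\mid\ell}(\N\fl\cdot\eta\epsilon_U(\fl)-1)\cdot L_f(\eta\epsilon_U,0).
\end{equation}

\subsection{Application to Artin $L$-series}\label{setup}

We now fix totally odd characters $\chi_i$ and coefficients $c_i$ as in Theorem \ref{padic}, together with the following data.
\begin{itemize}
\item[$\bullet$] A totally real Galois extension $L$ of $\QQ$, with group $G$, through which $\omega\epsilon$ and every $\chi_i\epsilon$ factor.
\item[$\bullet$] A set $\Omega$ as in Lemma \ref{section} for every subfield $F$ of $L$ and every $p$-group of automorphisms of $F$.
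\item[$\bullet$] A finite set of primes $S$ that contains $2$, $p$, the primes that ramify in $L$ and the primes needed to define the sets $\Omega$. It can be taken as large as we wish.
\item[$\bullet$] A prime $\ell\notin S$ that splits completely in $L(\mu_4)$.
\item[$\bullet$] A finite extension of $\QQ_p$ that contains the $c_i$ and the roots of unity of order $\ell|G|$. We write $\cO$ for its valuation ring, $\pi$ for a uniformiser, $\FF$ for the residue field and $\cO_0$ for the maximal unramified subring.
\end{itemize}

For an $\cO_0$-module $A$ we set $A_\cO:=A\otimes_{\cO_0}\cO$. We write $R$ for the completion of the localisation of $\cO_0[[\Gamma]]$ at $(p)$. This is a discrete valuation ring with residue field $\EE\cong\FF((T))$. The algebra $\cA$ is formed with respect to the characters $\chi_i\epsilon$ of $G$. By Proposition \ref{coeff}(i) it is spanned by the vectors $(a_n(\chi_i))_i$ with $n$ prime to $S$.

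Let $N\ge1$, and let $q\notin S\cup\{\ell\}$ be a prime that splits completely in $L(\mu_{4p^N})$. Let $\Delta$ be the Galois group of the subfield $k_q$ of $\QQ(\mu_q)$ of degree $p^N$; this field is real. For $n$ prime to $pq$ let $\{n\}\in\Delta\times\Gamma$ be its Artin symbol. We let $\varphi$ act on $R[\Delta]$ as the Frobenius automorphism on $\cO_0$ and as the $p$-th power map on $\Delta\times\Gamma$.

\begin{corollary}\label{finite level}
There are elements $\theta_{q,H}\in R[\Delta][H^\ab]$ for $H\le G$, and a homomorphism $\theta_q$ from the virtual characters of $G$ to $R_\cO[\Delta][1/p]^\times$, with the following properties.
\begin{itemize}
\item[(i)] For all characters $\chi$ of $G$ and all linear characters $\psi$ of $\Delta$ one has
\[ \psi(\theta_q(\chi))=(\ell\psi(\ell)[\ell]-1)^{\chi(1)}\,\cL_{S\cup\{q\}}(\chi\epsilon\psi). \]
\item[(ii)] $\theta_q(\Ind_H^G\eta)=\eta(\theta_{q,H})$ for every linear character $\eta$ of $H$.
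\item[(iii)] For every $p$-elementary subgroup $C\times P$ and linear character $\lambda$ of $C$, the tuple $(\lambda(\theta_{q,C\times U}))_U$ belongs to $\cT(P,R[\Delta])$.
\end{itemize}
\end{corollary}

\begin{proof}
Fix a finite quotient $\overline\Gamma$ of $\Gamma$, and take $f$ to be a large power of the product of the primes in $S\cup\{q\}$. For the field $L^H$ form the element
\[ \sum_\fc Z(\fc)1_\Omega(\fc)\{\N\fc\}\sigma_\fc\in\cO_0[\Delta\times\overline\Gamma][H^\ab], \]
where $\sigma_\fc$ is the Artin symbol. By (\ref{halved}), it does not depend on the choice of $\Omega$ and is compatible with change of $\overline\Gamma$. We define $\theta_{q,H}$ to be the limit.

The values of $\eta(\theta_{q,H})$ are those prescribed by claim (i) for $\chi=\Ind_H^G\eta$. The functions $\cL_{S\cup\{q\}}$ are non-zero and multiplicative in the character. So Brauer induction defines $\theta_q$ and gives claims (i) and (ii).

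Extension of ideals corresponds to the transfer on Artin symbols, and raises norms to the power of the degree. Proposition \ref{shintani}, with $F=L^C$, therefore gives claim (iii) over each ring $\cO_0[\Delta\times\overline\Gamma]$. The labellings of $\coprod_VP/V$ that produce these families form an inverse system of non-empty compact sets. Hence the claim passes to the limit.
\end{proof}

\section{Auxiliary primes}

We choose a generator $1+X$ of $\Delta$, so that $\EE[\Delta]=\EE[X]/(X^{p^N})$. In this section we prove the following result.

\begin{proposition}\label{aux}
There is a constant $d$, and for each $N\ge1$ a prime $q=q_N$ as in \S\ref{setup}, such that the following claims are valid for every character $\chi$ of $G$.
\begin{itemize}
\item[(i)] $\theta_q(\chi)$ belongs to $R_\cO[\Delta]$.
\item[(ii)] If $p^N>d\chi(1)$, then the image of $\theta_q(\chi)$ in $\EE[\Delta]$ is not divisible by $X^{d\chi(1)+1}$.
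\end{itemize}
\end{proposition}

\subsection{A reciprocity argument}

Write $G_S$ for the Galois group of the maximal extension of $\QQ$ unramified outside $S\cup\{\infty\}$, and $\kappa:G_S\to\Gamma\to\EE^\times$ for the tautological character. Let $V_1,\dots,V_r$ be the simple $\FF[G]$-modules. Set
\[ W_j:=V_j\otimes\EE(\kappa),\qquad W_j':=\Hom_\EE(W_j,\EE(1)), \]
and write $W$ and $W'$ for the respective direct sums.

Frobenius elements have infinite order in $\Gamma$. So $W$ and $W'$ have no local cohomology at any prime other than $p$, and have no $H^0$ or $H^2$ at $p$.

We write $H^1_+$ for the group of classes that are trivial on $\langle\tau\rangle$. We only use this for modules on which $\tau$ acts trivially, so the condition says that cocycles vanish at $\tau$. Set
\[ H_j:=H^1_+(G_S,W_j),\qquad H_j':=\ker\bigl(H^1(G_S,W_j')\to H^1(\QQ_p,W_j')\bigr), \]
with direct sums $H$ and $H'$. These spaces do not change if $S$ is enlarged.

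The groups $H_j$ and $H_j'$ are defined by dual local conditions. Apply the Greenberg--Wiles formula \cite[(8.7.9)]{NSW} to the finite quotients of a lattice in $W_j$. The place $p$ contributes $\dim W_j$ and the real place contributes $-\dim W_j$. Hence
\begin{equation}\label{dims}
\dim_\EE H_j=\dim_\EE H_j'.
\end{equation}

\begin{lemma}\label{cheb}
For each $N$ there is a prime $q$ as in \S\ref{setup} for which the reduction map
\[ H^1_+(G_{S\cup\{q\}},W\otimes\FF[\Delta]/(X^2))\to H \]
is zero.
\end{lemma}

\begin{proof}
We identify $H$ and $H'$ with spaces of representing cocycles. For $y\in H$ and $y'\in H'$ the class of $y'\cup y$ in $H^2(G_S,\EE(1))=H^2(G_S,\mu_p)\otimes\EE$ is locally trivial, and so is zero. We can thus choose continuous cochains $e=e_{y,y'}$, bilinear in $(y,y')$, such that
\[ g(a,w,b):=\bigl(ga+\langle y'(g),gw\rangle+b\,e(g),\ gw+b\,y(g),\ b\bigr) \]
defines an action of $G_S$ on $\EE(1)\oplus W\oplus\EE$.

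Suppose that $g$ fixes $L(\mu_p)$ and that $\kappa(g)\ne1$. Set $w_g:=(1-g)^{-1}y(g)$. Then
\[ (g-1)(0,w_g,1)=(\beta_g(y,y'),0,0),\quad\text{with}\quad\beta_g(y,y'):=e(g)+\langle y'(g),gw_g\rangle. \]
The form $\beta_g$ on $H\times H'$ is bilinear and depends continuously on $g$.

We first choose $q$. Let $\cH\subset G_S$ be the subgroup that fixes $L(\mu_{p^\infty})$. Evaluating cocycles gives a $G_S$-equivariant homomorphism
\[ \cH\to Z:=\bigoplus_j\bigl(\Hom_\EE(H_j,W_j)\oplus\Hom_\EE(H_j',W_j')\bigr), \]
whose image we call $J$. Choose $\gamma\in G_S$ that fixes $L(\mu_p)$ and has $t:=\kappa(\gamma)\ne1$. Its image in $G_S/\cH$ is central, and it acts as $t$ on $W$ and as $t^{-1}$ on $W'$.

It follows that no non-zero element of $H$ or $H'$ vanishes on $\cH$. It also follows that the absolutely simple modules $W_j$ and $W_j'$ are pairwise non-isomorphic. Together these facts imply that $J$ spans $Z$ over $\EE$. Moreover $\gamma+\gamma^{-1}$ acts on $Z$ as the scalar $t+t^{-1}$. So $J$ is a module over the infinite subring $\FF_p[t+t^{-1}]$ of $\EE$.

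For $h_1,h_2\in\cH$ one has
\[ e([h_1,h_2])=\langle y'(h_1),y(h_2)\rangle-\langle y'(h_2),y(h_1)\rangle. \]
Hence the forms $(y,y')\mapsto e(h)$, for $h\in[\cH,\cH]$, make up an $\FF_p[t+t^{-1}]$-module that spans $\bigoplus_j\Hom(H_j\otimes H_j',\EE)$. They are therefore Zariski dense in this space. By (\ref{dims}) the space contains non-degenerate forms.

Now fix $g$ with $\kappa(g)\ne1$ that acts trivially on $L_N:=L(\mu_{4p^N},v^{1/p}:v\in S)$. For $h\in[\cH,\cH]$ the element $gh$ has the same properties, and $\beta_{gh}=\beta_g+e(h)$. So $\beta_{gh}$ is non-degenerate for some $h$. These are open conditions. Chebotarev's theorem thus gives a prime $q\notin S\cup\{\ell\}$ that splits completely in $L_N$ and for which $\beta_{\Fr_q}$ is non-degenerate.

We claim that this prime has the stated property. An element $g$ acts on $\FF[\Delta]/(X^2)$ as $1+\vartheta(g)X$, for a homomorphism $\vartheta:G_{S\cup\{q\}}\to\FF_p$ that is ramified at $q$. Every $v\in S$ is a $p$-th power modulo $q$, and $k_q$ is real. So $\vartheta$ vanishes on the decomposition groups at $S\cup\{\infty\}$.

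Suppose that $y\in H$ lifts to a cocycle $y+Xb$ with $b(\tau)=0$. Then $db=-\vartheta\cup y$. Fix $y'\in H'$. The pair $\hat y:=(e,y)$ is a cocycle with values in the submodule $E:=\EE(1)\oplus W$ of the representation above. Hence
\[ z:=\vartheta\cup\hat y+d(0,b) \]
is a $2$-cocycle with values in $\EE(1)$. It vanishes on $\langle\tau\rangle$.

At each $v\in S\cup\{q\}$ the class $y'$ is locally trivial. So there is a locally equivariant projection ${\rm pr}_v:E\to\EE(1)$, and the local class of $z$ is $\vartheta\cup{\rm pr}_v(\hat y)$. This class is zero for $v\in S$. At $q$, the cocycle ${\rm pr}_q(\hat y)$ is the unramified homomorphism with value $\beta_{\Fr_q}(y,y')$ at $\Fr_q$. Since $\vartheta$ is ramified at $q$, the invariant of $z$ there is a non-zero multiple of $\beta_{\Fr_q}(y,y')$.

The local invariants of $z$ sum to zero. So $\beta_{\Fr_q}(y,y')=0$ for every $y'$, and hence $y=0$.
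\end{proof}

\subsection{The proof of Proposition \ref{aux}}

Let $F$ be a totally real field, $F_\infty$ its cyclotomic $\ZZ_p$-extension and $S'$ a finite set of primes containing $p$. Write $\fX^{\rm nar}_F$ for the Galois group of the maximal abelian pro-$p$ extension of $F_\infty$ that is unramified outside $S'\cup\{\infty\}$. Write $\fX_F$ for the quotient that corresponds to the maximal totally real subextension.

Suppose that $F/K$ is Galois and unramified outside $S'$, and set $\cG:=\Gal(F_\infty/K)$. The compactly supported cohomology of $\ZZ_p(1)$ along $F_\infty$ is a perfect complex of $\ZZ_p[[\cG]]$-modules. By duality and the weak Leopoldt theorem, its non-zero cohomology groups are the torsion module $\fX_F^{\rm nar}$ in degree two and $\ZZ_p$ in degree three. The same two theorems show that the inertia groups at the real places give an exact sequence
\begin{equation}\label{narrow}
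0\to\ZZ_p[[\cG]]/2\to\fX_F^{\rm nar}\to\fX_F\to0.
\end{equation}

If $\cG$ is abelian, let $g_{F/K}$ be the Deligne--Ribet pseudo-measure on $\cG$, normalised so that $(\eta\chi_{\rm cyc}^k)(g_{F/K})=L_{S'}(\eta,1-k)$. We use the abelian equivariant main conjecture in the following localised form.

\begin{theorem}[{Johnston--Nickel \cite{JN} for odd $p$; Kurihara \cite[Th.~4.1]{Kurihara} for all $p$}]\label{imc}
If $\cG$ is abelian, then $g_{F/K}$ generates the Fitting ideal of $\fX_F^{\rm nar}$ after localisation at any height one prime of $\ZZ_p[[\cG]]$ that contains $p$.
\end{theorem}

Now take $q$ as in Lemma \ref{cheb}, and set $F:=Lk_q$, $K:=\QQ$ and $S':=S\cup\{q\}$. Then $\cG$ is an open subgroup of $G\times\Delta\times\Gamma$. We define
\[ \mathcal M:=R[G\times\Delta]\otimes_{\ZZ_p[[\cG]]}\fX_F, \]
where $\sigma\in\cG$ is sent to $(\epsilon\chi_{\rm cyc})(\sigma)\sigma$. This extension of scalars is flat and kills $\ZZ_p$. So (\ref{narrow}) shows that $\mathcal M$ has finite length and finite projective dimension.

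An $R[G\times\Delta]$-lattice of finite projective dimension is projective. A projective lattice that is free after inverting $p$ is free \cite[Th.~(32.1)]{CR}. Hence $\mathcal M$ is the cokernel of a square matrix over $R[G\times\Delta]$.

Let $V$ be an $\cO[G]$-lattice with character $\chi$. This matrix gives a square presentation of the $R_\cO[\Delta]$-module $\mathcal M_V:=V^*\otimes_{\cO[G]}\mathcal M_\cO$. Its determinant $\delta(\chi)$ depends only on $\chi$, and is multiplicative in $\chi$.

Suppose that $\chi=\Ind_H^G\eta$ with $\eta$ linear. Apply Theorem \ref{imc} to the abelian extension $L^{[H,H]}k_q/L^H$, and use the compatibility of compactly supported cohomology with descent. We find that $\delta(\chi)$ and $\theta_q(\chi)$ differ by a unit of $R_\cO[\Delta]$. Here the first term of (\ref{narrow}) accounts for the factor $2^{-\chi(1)}$ in (\ref{interp}), and $\ell\{\ell\}-1$ is a unit. By Brauer induction the same is true of every character $\chi$. This proves claim (i).

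For claim (ii), let $\overline V$ be a simple $\FF[G]$-module. Let $j$ be the index for which $V_j$ is the twist of $\overline V$ by $\omega\epsilon$. A central element of $\cG$ acts on $W_j\otimes\FF[\Delta]$ by a scalar other than $1$. So the inflation-restriction sequence gives, for $a=1,2$, an isomorphism
\[ \Hom_\EE(\mathcal M_{\overline V}/X^a,\EE)\cong H^1_+(G_{S'},W_j\otimes\FF[\Delta]/(X^a)). \]
By Lemma \ref{cheb} the right-hand side has dimension $\dim H_j$ for both values of $a$. Hence $X\mathcal M_{\overline V}=X^2\mathcal M_{\overline V}$. Since $X$ is nilpotent, we get $X\mathcal M_{\overline V}=0$ and $\dim\mathcal M_{\overline V}=\dim H_j$.

Set $d:=\dim_\EE H$, which does not depend on $N$. Filtering $V/\pi$ by simple modules gives $\dim_\EE(\mathcal M_V/\pi)\le d\chi(1)$. Finally, diagonalise the presentation of $\mathcal M_V/\pi$ over $\EE[X]/(X^{p^N})$. Its determinant is a unit times $X^{\dim(\mathcal M_V/\pi)}$, and claim (ii) follows. \qed

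\section{The proofs of the main results}

\subsection{Passage to the limit}\label{limit section}

Fix primes $q_N$ as in Proposition \ref{aux}, with groups $\Delta_N$, and fix a non-principal ultrafilter on the set of indices $N$. Let $R^*$ be the inverse limit over $m$ of the ultrapowers of $R/p^m$. This is a complete discrete valuation ring with uniformiser $p$, and it contains $R$. Set $A:=R^*[[X]]$.

For fixed $m$ and large $N$ one has $R[\Delta_N]/(p^m,X^m)=R[X]/(p^m,X^m)$. So there is a ring homomorphism
\[ \lim:\prod_NR[\Delta_N]\to A. \]
It commutes with $\varphi$ if we set $\varphi(X):=(1+X)^p-1$.

The endomorphism $\varphi$ extends to a lift of Frobenius on the discrete valuation ring $A_{(p)}$. Let $B$ be the ring of Witt vectors of an algebraic closure of the residue field of $A_{(p)}$. The universal property of Witt vectors gives a $\varphi$-equivariant embedding $A_{(p)}\to B$ that induces the inclusion on residue fields. We note that
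\begin{equation}\label{intersect}
B_\cO\cap A_\cO[1/p]=A_\cO\quad\text{and}\quad R^*_\cO\cap R_\cO[1/p]=R_\cO.
\end{equation}

\begin{theorem}\label{core}
For each character $\chi$ of $G$ set $\theta(\chi):=\lim\theta_{q_N}(\chi)\in A_\cO$. Then the following claims are valid.
\begin{itemize}
\item[(i)] The vector $(\theta(\chi_i\epsilon))_i$ is a unit of $\cA_{B_\cO}$.
\item[(ii)] The vector $(\cL_S(\chi_i))_i$ belongs to $\cA_{R_\cO}$.
\end{itemize}
\end{theorem}

\begin{proof}
Set $t_H:=\lim\theta_{q_N,H}\in A[H^\ab]$. By Proposition \ref{aux}(ii), no $\theta(\chi)$ is divisible by $\pi$, and so each is a unit of $B_\cO$. By Corollary \ref{finite level}(ii), each $t_H$ is therefore a unit of $B[H^\ab]$, and $\theta$ is attached to $(t_H)_H$.

The property in Corollary \ref{finite level}(iii) passes to the limit, since we can take the limit of the labels on $\coprod_VP/V$. Claim (i) now follows from Theorem \ref{criterion} and Proposition \ref{coeff}(iii).

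The element $u:=\lim\,(\ell[\ell]-1)(1-[q_N])$ is a unit of $R^*$. Each $q_N$ splits completely in $L(\mu_4)$. So Corollary \ref{finite level}(i), with $\psi$ trivial, gives
\[ \theta(\chi_i\epsilon)|_{X=0}=u^{\chi_i(1)}\cL_S(\chi_i). \]
By claim (i) and Proposition \ref{coeff}(ii), the vector $(u^{-\chi_i(1)}\theta(\chi_i\epsilon))_i$ belongs to $\cA_{B_\cO}$. Write it in terms of an $\cO$-basis of $\cA$. Its coefficients lie in $B_\cO$ and in $A_\cO[1/p]$, and hence in $A_\cO$ by (\ref{intersect}).

Setting $X=0$, we find that $(\cL_S(\chi_i))_i$ is a combination of this basis with coefficients in $R^*_\cO$. These coefficients also lie in $R_\cO[1/p]$, so claim (ii) follows from (\ref{intersect}).
\end{proof}

\subsection{The proof of Theorem \ref{padic}}

\subsubsection{}\label{proof i}

To prove claim (i) we may scale the $c_i$ and assume that $a_n\in\cO$ for all $n$ prime to $M$. We must show that $\sum_ic_i\cL_M(\chi_i)\in R_\cO$.

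Take $S$ to contain the primes dividing $M$, and let $S_1$ be the set of the remaining primes of $S$. For $n$ prime to $S$ consider the power series
\[ \sum_ic_i\,a_n(\chi_i)\prod_{v\in S_1}P_v(\chi_i,t_v)^{-1} \]
in the variables $t_v$. Its coefficients have the form $a_{n'}$ with $n'$ prime to $M$, and so lie in $\cO$. Its product with $\prod_{i,v}P_v(\chi_i,t_v)$ is therefore a polynomial over $\cO$.

Each $P_v(\chi_i,[v])$ is a unit of $R_\cO$, because the image of $[v]$ in $\EE$ is transcendental over $\FF$. So we may substitute $t_v=[v]$. With $c_i':=c_i\prod_{v\in S_1}P_v(\chi_i,[v])^{-1}$ we find that $\sum_ic_i'a_n(\chi_i)\in R_\cO$ for all $n$ prime to $S$.

The linear form with coefficients $c_i'$ is thus integral on $\cA_{R_\cO}$. By Theorem \ref{core}(ii) one has
\[ \sum_ic_i\cL_M(\chi_i)=\sum_ic_i'\cL_S(\chi_i)\in R_\cO, \]
as required.

\subsubsection{}

Claim (i) shows that the supremum in claim (ii) is at most the maximum. For the converse we assume that the supremum is at most $1$. By Proposition \ref{coeff}(i) it is enough to show that the linear form $c=(c_i)_i$ is integral on $\cA$.

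For a prime $r\notin S$ set $b_r:=\lim\{r\}\in A$. This element is congruent to $[r]$ modulo $X$. By Theorem \ref{core}(i), the vector $v$ with coordinates $v_i:=(\ell b_\ell-1)^{-\chi_i(1)}\theta(\chi_i\epsilon)$ is a unit of $\cA_{B_\cO}$. For a finite set $Q$ of primes outside $S$ consider
\[ F_Q(X):=\sum_ic_i\,v_i\prod_{r\in Q}P_r(\chi_i,b_r)\in A_\cO[1/p]. \]

Let $\zeta$ be a root of unity of $p$-power order. By Corollary \ref{finite level}(i), the value $F_Q(\zeta-1)$ is the limit of the elements $\sum_ic_i\cL_{S\cup Q\cup\{q_N\}}(\chi_i\psi_N)$, where $\psi_N$ is the character of $\Delta_N$ that sends $1+X$ to $\zeta$. So $F_Q(\zeta-1)$ is integral. As the order of $\zeta$ grows, $|F_Q(\zeta-1)|$ tends to the largest absolute value of a coefficient of $F_Q$. Hence $F_Q\in A_\cO$.

Each conjugacy class of $\Gal(L(\mu_4)/\QQ)$ contains $\Fr_r$ for infinitely many primes $r$, and the corresponding elements $b_r$ have distinct images in the residue field of $B$. By Lagrange interpolation, each coefficient of $(P_r(\chi_i,t))_i$ is a $B$-linear combination of vectors $(P_{r'}(\chi_i,b_{r'}))_i$. The primes $r'$ can be taken outside any given finite set. So the vectors $(\prod_{r\in Q}P_r(\chi_i,b_r))_i$ span $\cA_{B_\cO}$.

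It follows that $c$ is integral on $v\cdot\cA_{B_\cO}=\cA_{B_\cO}$, and hence on $\cA$. \qed

\subsection{The proofs of Theorem \ref{global} and Corollary \ref{zeta}}

\subsubsection{}

We use the notation of Theorem \ref{global} and fix $j\ge1$. By Siegel's theorem $D(-j)$ is algebraic. It is enough to prove that it is integral for an arbitrary prime $p$ and an arbitrary embedding $\overline\QQ\to\overline\QQ_p$.

Set $\chi_i':=\chi_i\omega^j$ and $\delta_i:=\Det(1-\tau)(\chi_i')$. Then $\delta_i=2^{\chi_i(1)}$ if $\chi_i'$ is totally odd. In all other cases $\delta_i=0$, and also $L(\chi_i,-j)=0$ by the functional equation. Set
\[ c_i':=c_i\,\delta_i\,P_p(\chi_i,p^j)^{-1}=c_i\,\delta_i\sum_{e\ge0}a_{p^e}(\chi_i)p^{ej}. \]

Fix $n$ prime to $p$. By Proposition \ref{coeff}, the vector $(\delta_i)_i$ is an integral combination of vectors $(a_m(\chi_i'))_i$ with $m$ prime to $pn$. Hence $\sum_ic_i'a_n(\chi_i')$ is a convergent integral combination of the numbers $a_{p^emn}$, and so is integral.

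Theorem \ref{padic}(i) now shows that $\sum c_i'\cL_p(\chi_i')$ has norm at most $1$, where the sum is over those $i$ for which $\chi_i'$ is totally odd. By (P) and the hypothesis on the $\chi_i$, this element has no poles. It is therefore a power series with integral coefficients. By (\ref{interp}) its value at $\langle\cdot\rangle^j$ is $D(-j)$. This proves Theorem \ref{global}. \qed

\subsubsection{}

For Corollary \ref{zeta} let $\chi_i$ be the permutation character of $K_i$, and let $\gamma$ be a topological generator of $\Gamma$. The only linear constituent of $\chi_i$ is the trivial character, and it occurs once.

For claim (i), apply Theorem \ref{padic}(i) to the characters $\chi_i\omega^{k-1}$ and the coefficients $m^{-1}c_iP_p(\chi_i,p^{k-1})^{-1}$. By (P), the resulting combination has no pole if $\omega^k\ne1$, and in that case $w_k$ is prime to $p$. If $\omega^k=1$, then its pole is removed on multiplying by $\langle\gamma\rangle\gamma-1$. The value of this factor at $\langle\cdot\rangle^{k-1}$ is $\langle\gamma\rangle^k-1$, which generates $w_k\ZZ_p$. Evaluating at $\langle\cdot\rangle^{k-1}$, for every $p$, gives claim (i).

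For claim (ii) we use the characters $\chi_i\omega^{-1}$ and the coefficients $m^{-1}c_i$. We multiply by $\langle\gamma\rangle\gamma-1$ and evaluate at $\langle\cdot\rangle^{-1}$. The $i$-th term becomes $-m^{-1}c_i2^{-[K_i:\QQ]}\log_p\langle\gamma\rangle$ times the residue at $s=1$ of the $p$-adic zeta function of $K_i$. By Colmez \cite{Colmez} this residue is
\[ 2^{[K_i:\QQ]-1}\,\frac{h_{K_i}R_{K_i,p}}{\sqrt{D_{K_i}}}\prod_{\mathfrak p\mid p}(1-\N\mathfrak p^{-1}). \]
The claim follows because $\tfrac12\log_p\langle\gamma\rangle$ generates $p\ZZ_p$. \qed

\subsection{The proof of Theorem \ref{white}(ii)}

If $K$ is not totally real, then the Stickelberger element is zero. So assume that $K$ is totally real. Form $\cA$ with respect to all irreducible characters $\chi$ of $\Gal(L/K)$, and write $\chi^\QQ$ for the induction of $\chi$ to $\Gal(\overline\QQ/\QQ)$. Let $S$ be a large enough set of primes that contains those below $\Pi\cup\Pi'$.

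For $n$ prime to $S$ the vector $(a_n(\chi^\QQ))_\chi=\sum_{\N\fn=n}(a_\fn(\chi))_\chi$ lies in $\cA$. By Theorem \ref{core}(ii), some element of $\cA_{R_\cO}$ therefore has $\chi$-coordinate $\cL_S(\chi^\QQ)$ for every totally odd $\chi$. We multiply it by the following elements of $\cA_{R_\cO}$:
\begin{itemize}
\item[$\bullet$] $\Det(1-\tau_v)$ for each real place $v$ of $K$, where $\tau_v$ is a complex conjugation at $v$;
\item[$\bullet$] $\Det(1-[\N v]\Fr_v)^{-1}$ for each place $v$ above $S$ that is not in $\Pi$;
\item[$\bullet$] $\Det(1-\N v\,[\N v]\Fr_v)$ for each $v\in\Pi'$.
\end{itemize}
Call the product $\Theta$. If $\chi$ is totally odd, then $\Theta_\chi$ is the $p$-adic $L$-function that interpolates the values $L_{\Pi,\Pi'}(\chi\nu,0)$. Otherwise $\Theta_\chi$ and $L_{\Pi,\Pi'}(\chi,0)$ are both zero.

By (P), a pole of $\cL_S(\chi^\QQ)$ is simple and lies at a point $\langle\cdot\rangle^{-1}\nu$ for which $\chi$ is the restriction of $(\omega\nu)^{-1}$. In that case $\mu_p\subset L$. So $\Pi'$ is non-empty, and the factor at any $v\in\Pi'$ vanishes at that point. Restoring Euler factors at places outside $\Pi$ creates no poles, by (P) with $M=p$. Hence no coordinate of $\Theta$ has a pole.

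Since $R_\cO\cap\cO[[\Gamma]][1/p]=\cO[[\Gamma]]$, it follows that $\Theta\in\cA_{\cO[[\Gamma]]}$. Its value at the trivial character of $\Gamma$ thus lies in $\cA$. For odd $p$, Ellerbrock and Nickel \cite{EN} have shown that the interpolation formula for $p$-adic Artin $L$-series always holds at $s=0$. This value is therefore $(L_{\Pi,\Pi'}(\chi,0))_\chi$.

Finally, $\cA$ is stable under $\chi\mapsto\check\chi$, and the Stickelberger element has rational coefficients. So the claim follows from Theorem \ref{white}(i) and faithful flatness. \qed

\begin{thebibliography}{99}

\bibitem{Amitsur} S. A. Amitsur, On the characteristic polynomial of a sum of matrices, Linear and Multilinear Algebra 8 (1980), 177--182.

\bibitem{BBDS} D. Bullach, D. Burns, A. Daoud and S. Seo, Dirichlet $L$-series at $s=0$ and the scarcity of Euler systems, arXiv:2111.14689.

\bibitem{BS} D. Burns and T. Sano, On non-commutative Iwasawa theory and derivatives of Euler systems, arXiv:2211.00276.

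\bibitem{CN} Pi. Cassou-Nogu\`es, Valeurs aux entiers n\'egatifs des fonctions z\^eta et fonctions z\^eta $p$-adiques, Invent. Math. 51 (1979), 29--59.

\bibitem{Colmez} P. Colmez, R\'esidu en $s=1$ des fonctions z\^eta $p$-adiques, Invent. Math. 91 (1988), 371--389.

\bibitem{CR} C. W. Curtis and I. Reiner, Methods of Representation Theory, Vol. I, Wiley, 1981.

\bibitem{DK} S. Dasgupta and M. Kakde, On the Brumer--Stark conjecture, Ann. of Math. 197 (2023), 289--388.

\bibitem{DKSW} S. Dasgupta, M. Kakde, J. Silliman and J. Wang, The Brumer--Stark conjecture over $\ZZ$, arXiv:2310.16399.

\bibitem{Deligne} P. Deligne, Les constantes des \'equations fonctionnelles des fonctions $L$, in: Modular Functions of One Variable II, Lecture Notes in Math. 349, Springer, 1973, 501--597.

\bibitem{DR} P. Deligne and K. Ribet, Values of abelian $L$-functions at negative integers over totally real fields, Invent. Math. 59 (1980), 227--286.

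\bibitem{Dress} A. Dress, The ring of monomial representations I, J. Algebra 18 (1971), 137--157.

\bibitem{EN} N. Ellerbrock and A. Nickel, Integrality of Stickelberger elements and annihilation of natural Galois modules, arXiv:2203.12945.

\bibitem{Greenberg} R. Greenberg, On $p$-adic Artin $L$-functions, Nagoya Math. J. 89 (1983), 77--87.

\bibitem{JN} H. Johnston and A. Nickel, An unconditional proof of the abelian equivariant Iwasawa main conjecture and applications, Amer. J. Math.; arXiv:2010.03186.

\bibitem{Kakde} M. Kakde, The main conjecture of Iwasawa theory for totally real fields, Invent. Math. 193 (2013), 539--626.

\bibitem{KN} D. Kriz and A. C. Nordentoft, Horizontal $p$-adic $L$-functions, arXiv:2310.20678.

\bibitem{Kurihara} M. Kurihara, On class groups and Iwasawa modules of CM-fields, available at \texttt{kurihara.math.keio.ac.jp/ClassGroupsIwasawaModules.pdf}.

\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, Cohomology of Number Fields, 2nd ed., Springer, 2008.

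\bibitem{Oliver} R. Oliver, Whitehead Groups of Finite Groups, London Math. Soc. Lecture Note Ser. 132, Cambridge Univ. Press, 1988.

\bibitem{RW} J. Ritter and A. Weiss, On the `main conjecture' of equivariant Iwasawa theory, J. Amer. Math. Soc. 24 (2011), 1015--1050.

\bibitem{Scholze} P. Scholze, On the $p$-adic cohomology of the Lubin--Tate tower, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018), 811--863.

\bibitem{Serre} J.-P. Serre, Linear Representations of Finite Groups, Springer, 1977.

\bibitem{Shintani} T. Shintani, On evaluation of zeta functions of totally real algebraic number fields at non-positive integers, J. Fac. Sci. Univ. Tokyo Sect. IA 23 (1976), 393--417.

\bibitem{TW} R. Taylor and A. Wiles, Ring-theoretic properties of certain Hecke algebras, Ann. of Math. 141 (1995), 553--572.

\bibitem{Wiles} A. Wiles, The Iwasawa conjecture for totally real fields, Ann. of Math. 131 (1990), 493--540.

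\end{thebibliography}

\end{document}
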